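\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\X}{\mathcal X}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Traces and conjugacy classes]{Traces that separate conjugacy classes\\ in free groups and special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two elements of a free group, or of an orientable surface group, are conjugate as soon as they have the same trace under every representation in $\SL_8(\C)$. We also show that every virtually compact special group with unique roots, such as the fundamental group of a closed hyperbolic $3$--manifold, has a finite-dimensional character that separates all of its conjugacy classes. It follows that the conjugacy separability growth of these groups is polynomial.
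\end{abstract}

\maketitle

Let $\Gamma$ be a finitely generated group. Two elements $u$, $v\in\Gamma$ are \emph{$\SL_n$--equivalent} if $\Tr\rho(u)=\Tr\rho(v)$ for every homomorphism $\rho\colon\Gamma\to\SL_n(\C)$. Conjugate elements have this property. This article is about the converse: can traces in one fixed dimension tell all conjugacy classes apart?

For $n=2$ they cannot. R.~Horowitz \cite{Hor} found arbitrarily large families of pairwise non-conjugate $\SL_2$--equivalent elements in a non-abelian free group, and B.~Randol \cite{Ran} deduced that the length spectrum of a hyperbolic surface has unbounded multiplicity. For $n\geq3$ the question has remained open; see \cite{And, KLSS, LLM}. To our knowledge, no non-conjugate $\SL_n$--equivalent pair in a free group has been found, and such pairs had not been ruled out for any $n$.

The closest earlier work is that of S.~Lawton, L.~Louder and D.~B.~McReynolds \cite{LLM}. They separate any given conjugacy class of a free or surface group from all the others, by a character whose dimension depends on the class. They also single out the problem of finding one character that works for all classes, and search by computer for $\SL_3$--equivalent positive words.

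\begin{thm}
\label{thm:Free}
Let $\Gamma$ be a finitely generated free group, or the fundamental group of a closed orientable surface of genus at least $2$. If $n\geq 8$, any two $\SL_n$--equivalent elements of $\Gamma$ are conjugate. For two positive words in a basis of a free group, the same holds for $n\geq4$.
\end{thm}

We do not decide the cases $3\leq n\leq7$, nor the case $n=3$ for positive words.

If the dimension is allowed to depend on the group, the method applies much more widely. A group has \emph{unique roots} if $u^N=v^N$ with $N\geq1$ implies $u=v$. A subgroup of a group $G$ is a \emph{virtual retract} if it is a retract of a finite index subgroup of $G$.

\begin{thm}
\label{thm:Special}
Let $\Gamma$ be a group with unique roots. Suppose that a finite index subgroup of $\Gamma$ is a virtual retract of a finitely generated right-angled Artin group. Then there is a homomorphism $\rho\colon\Gamma\to\GL_n(\R)$, for some $n$, such that two elements $u$, $v\in\Gamma$ are conjugate if and only if $\Tr\rho(u)=\Tr\rho(v)$.
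\end{thm}

By work of F.~Haglund and D.~Wise \cite{HW}, the second hypothesis holds for every virtually compact special group. The theorem therefore covers finitely generated right-angled Artin groups and their finite index subgroups, torsion-free cubulated hyperbolic groups \cite{Agol}, and fundamental groups of orientable hyperbolic $3$--manifolds of finite volume \cite{Agol, Wise}.

These groups are known to be conjugacy separable \cite{Min, MZ, HWZ}, which means that non-conjugate elements stay non-conjugate in some finite quotient. The \emph{conjugacy separability growth} measures how large this quotient must be for elements of length at most $\ell$. For free and surface groups, the best upper bound that we know of is of the type $\ell^{\,\ell^2}$ \cite{LLM}. As observed in \cite{LLM}, a separating character yields a polynomial bound.

\begin{thm}
\label{thm:Growth}
Let $\Gamma$ be as in Theorem~{\upshape\ref{thm:Special}}, with a finite generating set. There are constants $n$ and $C$ such that any two non-conjugate elements of length at most $\ell$ have non-conjugate images under some homomorphism $\Gamma\to\GL_n(\F_p)$, with $p\leq C\ell$ prime. In particular, the conjugacy separability growth of $\Gamma$ is $O(\ell^{\,n^2})$. For a free group one can take $n=8$.
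\end{thm}

Our first step resembles an argument of F.~Bonahon and H.~Wong \cite{BW}. They cut a punctured surface along ideal arcs, write the trace of a curve as a sum over signs placed at the crossing points, and let the shear parameters in this state sum become non-commuting. They then prove that their quantum trace is injective by recovering a simple curve from the term of highest degree. Their variables commute up to scalars, so that this term essentially records how many times each arc is crossed. For a curve with self-intersections, this is too little information.

We also use a state sum and its highest term, but take matrices as shear parameters, with unrelated matrices for the two ways of crossing an arc. (Matrix-valued coordinates of this kind are familiar from \cite{GK}.) The highest term is then the trace of a \emph{positive} word in these matrices. A second state sum extracts from it the correlations between any four letters of the word.

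What remains is a reconstruction problem for necklaces \cite{ACKR}. F.~A.~Gr\"unbaum and C.~C.~Moore \cite{GM} proved that a rational-valued function on a finite cyclic group is determined up to translation by its correlations of order $6$; see also \cite{Peb1}. This would already give Theorem~\ref{thm:Free} with $12$ and $6$ in place of $8$ and $4$. We refine their Fourier-theoretic method to show that order $4$ suffices for sets (Theorem~\ref{thm:Deck}). This was known for a subset of a cyclic group of odd order \cite{Peb2}, and we have not seen it proved for even order. Order $3$ does not suffice \cite{GM, KK}.

\section{Traces as state sums}

\subsection{Words}

Let $G$ be a right-angled Artin group with a set $\X$ of $r$ generators. Its defining relations say that certain pairs of distinct generators, called \emph{adjacent}, commute. The group is free when no pair is adjacent.

A \emph{letter} is a generator or the inverse of a generator. We write $\bar y$ for the inverse of the letter $y$, and $|y|\in\X$ for the underlying generator. Two letters are adjacent when their generators are. In particular, $y$ is adjacent neither to $y$ nor to $\bar y$.

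A word $w=y_1y_2\dots y_L$ will always be extended to an $L$--periodic sequence $(y_i)_{i\in\Z}$. It is \emph{cyclically reduced} if there are no positions $i<j$ such that $y_j=\bar y_i$ and all letters strictly between these positions are adjacent to $y_i$. A shortest word in a conjugacy class is cyclically reduced, and so are its powers.

\subsection{Matrix-valued shear parameters}

\begin{lem}
\label{lem:Projections}
There are a $\Q$--vector space $W$ and idempotents $P_y\in\operatorname{End}(W)$, one for each letter $y$, such that:
\begin{enumerate}
\item $P_yP_{\bar y}=0$;
\item $P_y$ and $P_z$ commute when $y$ and $z$ are adjacent;
\item $\kappa(w)=\Tr(P_{y_1}\dots P_{y_L})$ is non-zero for every cyclically reduced word $w=y_1\dots y_L$.
\end{enumerate}
One can take $\dim W=2$ if $G$ is free, and $\dim W=2^r$ in general.
\end{lem}

\begin{proof}
We use the fact that a product of rank one idempotents has non-zero trace exactly when no two cyclically consecutive factors have product $0$.

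If $G$ is free, choose distinct lines $D_y\subset\Q^2$, one for each letter, and let $P_y$ be the projection onto $D_y$ along $D_{\bar y}$. Then $P_yP_z=0$ only for $z=\bar y$, which gives (1) and (3).

In general, let $W=\bigotimes_{x\in\X}\Q^2$ and $P_y=\bigotimes_x P_y^{x}$, where
$$
P_x^{x}=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
P_{\bar x}^{x}=\begin{pmatrix}0&0\\0&1\end{pmatrix},
$$
where $P_y^x=1$ if $y$ is adjacent to $x$, and where $P_y^x=\frac12\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$ for all other letters $y$. Properties (1) and (2) are checked factor by factor. In the factor indexed by $x$, delete the identity matrices from the product in (3). The trace of what is left can vanish only if $P_x^x$ and $P_{\bar x}^x$ are cyclically consecutive, and this does not happen for a cyclically reduced word.
\end{proof}

A \emph{system of shear matrices} assigns to each letter $y$ an invertible $m\times m$ matrix $X_y$, over a field of characteristic $0$, so that $X_y$ and $X_z$ commute when $y$ and $z$ are adjacent. No relation is imposed between $X_y$ and $X_{\bar y}$. For a word $w=y_1\dots y_L$, set $X_w=X_{y_1}\dots X_{y_L}$.

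Given such a system and a variable $t$, define
\begin{equation}
\label{eq:Rho}
\rho_X(y)=t\,P_y\otimes X_y+(1-P_y-P_{\bar y})\otimes 1+t^{-1}P_{\bar y}\otimes X_{\bar y}^{-1}.
\end{equation}
By Lemma~\ref{lem:Projections}, $\rho_X(y)\rho_X(\bar y)=1$, and the images of adjacent letters commute. Therefore $\rho_X$ is a representation of $G$, of dimension $m\dim W$.

\subsection{The term of highest degree}

Write the right hand side of (\ref{eq:Rho}) as $\sum_{s}t^sP_y^{(s)}\otimes X_y^{(s)}$, with $s\in\{1,0,-1\}$. A \emph{state} for $w=y_1\dots y_L$ assigns such a number $s_i$ to each position. Expanding the product gives
\begin{equation}
\label{eq:StateSum}
\Tr\rho_X(w)=\sum_{\text{states}}t^{s_1+\dots+s_L}\,
\Tr\bigl(P_{y_1}^{(s_1)}\dots P_{y_L}^{(s_L)}\bigr)\,
\Tr\bigl(X_{y_1}^{(s_1)}\dots X_{y_L}^{(s_L)}\bigr).
\end{equation}

When $G$ is free, only the signs $s_i=\pm1$ contribute. We can then view $G$ as the fundamental group of a punctured surface that is cut into a polygon by $r$ ideal arcs, and a letter as a way of crossing one of these arcs. In this case (\ref{eq:StateSum}) is a matrix version of the state sum of \cite[\S1]{BW}.

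\begin{prop}
\label{prop:Top}
Let $u$ and $v$ be cyclically reduced words. Suppose that $\Tr\rho_X(u)=\Tr\rho_X(v)$ as Laurent polynomials in $t$, both for a given system $X$ and for the system in which every $X_y$ is the identity. Then $u$ and $v$ have the same length, and $\Tr X_u=\Tr X_v$.
\end{prop}

\begin{proof}
In (\ref{eq:StateSum}) the degree in $t$ is at most $L$, and the coefficient of $t^L$ is $\kappa(w)\Tr X_w$. The identity system shows that $u$ and $v$ have the same length and that $\kappa(u)=\kappa(v)\neq0$. The given system then shows that $\Tr X_u=\Tr X_v$.
\end{proof}

\section{Correlations in a cyclic group}

This section is devoted to the following statement.

\begin{thm}
\label{thm:Deck}
Let $(E_\alpha)$ and $(E'_\alpha)$ be two families of subsets of $\Z/L$, with the same index set. Suppose that
$$
\Bigl|\,\bigcap_{a=1}^4(E_{\alpha_a}-k_a)\Bigr|=\Bigl|\,\bigcap_{a=1}^4(E'_{\alpha_a}-k_a)\Bigr|
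$$
for all indices $\alpha_1,\dots,\alpha_4$ and all $k_1,\dots,k_4\in\Z/L$. Then there is a $k\in\Z/L$ such that $E'_\alpha=E_\alpha+k$ for every $\alpha$.
\end{thm}

\subsection{The multiplier}

Repetitions are allowed in the hypothesis, so that it also holds for intersections of fewer than four sets. We may consequently add the set $\Z/L$ to both families.

Let $\zeta=\mathrm e^{2\pi\mathrm i/L}$ and $\omega=\mathrm e^{2\pi\mathrm i/3}$. For $f\in\C[s]/(s^L-1)$ and $j\in\Z/L$, write $\widehat f(j)=f(\zeta^j)$. Set $f_\alpha=\sum_{i\in E_\alpha}s^i$ and $f'_\alpha=\sum_{i\in E'_\alpha}s^i$. The Fourier transform of the hypothesis is
\begin{equation}
\label{eq:Four}
\prod_{a=1}^4\widehat f_{\alpha_a}(j_a)=\prod_{a=1}^4\widehat{f'}_{\!\alpha_a}(j_a)
\qquad\text{whenever } j_1+j_2+j_3+j_4=0.
\end{equation}

Let $J$ be the set of those $j$ for which some $\widehat f_\alpha(j)$ is non-zero. It contains $0$. In (\ref{eq:Four}), take $j_3=j_4=0$ and use the set $\Z/L$ for the last two factors. We see that the products $\widehat f_\alpha(j)\overline{\widehat f_\beta(j)}$ are the same for both families. Hence every $\widehat{f'}_{\!\alpha}$ vanishes outside $J$, and
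$$
\widehat{f'}_{\!\alpha}(j)=c(j)\widehat f_\alpha(j)\qquad\text{for } j\in J,
$$
where $c(j)\in\Q(\zeta)$ is independent of $\alpha$. We have $|c(j)|=1$, $c(0)=1$ and $c(-j)=c(j)^{-1}$. By (\ref{eq:Four}), the formula
$$
c(j-j')=c(j)/c(j')
$$
gives a well-defined extension of $c$ to the difference set $J-J$.

Translating the second family multiplies $c$ by a character of $\Z/L$, and all characters arise in this way. We must show that $c=1$ after a suitable translation.

For a divisor $d$ of $L$, let $Z_d\subset\Z/L$ be the subgroup of order $d$, and let $U_d$ be its set of generators. The Chinese Remainder Theorem shows that
\begin{equation}
\label{eq:Differences}
U_d-U_d=2Z_d.
\end{equation}
For $u$ prime to $L$, the automorphism $\sigma_u\colon\zeta\mapsto\zeta^u$ sends $\widehat f_\alpha(j)$ to $\widehat f_\alpha(uj)$. Therefore $c(uj)=\sigma_u c(j)$, and $J$ is a union of sets $U_d$. We say that $d$ \emph{occurs} if $U_d\subset J$.

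If $J$ lies in a proper subgroup, all the sets have a common period smaller than $L$, and we conclude by induction on $L$. We therefore assume that $J$ generates $\Z/L$. Each Sylow subgroup of $\Z/L$ is then contained in some $Z_m$ for which $m$ occurs.

The next lemma will be used twice.

\begin{lem}
\label{lem:Congruence}
Assign a sign $\epsilon_d$ to each $d$ that occurs. Let $\mathfrak p$ be a maximal ideal of $\Z[\omega]$, above the prime $p$, and let $g_+$, $g_-\in\Z[\omega]_{\mathfrak p}[s]/(s^L-1)$. Suppose that $\widehat g_\pm$ is supported in the union of the $U_d$ with $\epsilon_d=\pm1$, and that $g_+\equiv g_-\not\equiv0$ modulo $\mathfrak p$. Then two numbers $d'$ and $d=p^kd'$, with $k\geq1$, occur with opposite signs.
\end{lem}

\begin{proof}
The element $g_\pm$ is annihilated by the product of the cyclotomic polynomials $\Phi_d(s)$ with $\epsilon_d=\pm1$. The common reduction of $g_+$ and $g_-$ is non-zero and is annihilated by both products. These products therefore have a common root in characteristic $p$. In that characteristic, the multiplicative order of any root of $\Phi_d$ is the prime-to-$p$ part of $d$.
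\end{proof}

\subsection{The primes greater than 3}

\begin{lem}
\label{lem:Large}
After a translation, $c=1$ on $6Z_d$ for every $d$ that occurs.
\end{lem}

\begin{proof}
Let $h$, $h'\in6Z_d$. There is a $j\in U_d$ such that $j+h$ and $j+h+h'$ are also in $U_d$. Indeed, $h$ and $h'$ add no constraint at the primes $2$ and $3$, and there are at most three residues to avoid modulo each prime $p\geq5$. Then
$$
c(h+h')=\frac{c(j+h+h')}{c(j+h)}\,\frac{c(j+h)}{c(j)}=c(h')\,c(h).
$$
Thus $c$ restricts to a character $h\mapsto\zeta^{k_dh}$ of $6Z_d$, with $k_d$ defined modulo $|6Z_d|$. These characters agree on the intersections of their domains, so that the congruences $k\equiv k_d$ are pairwise compatible. By the Chinese Remainder Theorem they have a common solution. Translate accordingly.
\end{proof}

\subsection{The prime 3}

\begin{lem}
\label{lem:Three}
After a further translation, $c$ is constant and equal to $\pm1$ on each $U_d\subset J$.
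\end{lem}

\begin{proof}
If $j$, $j'\in U_d$ differ by an element of $3Z_d$, then $j-j'\in6Z_d$ by (\ref{eq:Differences}), and $c(j)=c(j')$. When $3$ does not divide $d$, the function $c$ is thus constant on $U_d$, and equal to $\pm1$ because $c(-j)=c(j)^{-1}$. This settles the case where $3$ does not divide $L$. We now assume that it does, and write $\beta(j)\in\{0,1,-1\}$ for the residue of $j$ modulo $3$.

Suppose that $3$ divides $d$. Then $U_d$ meets two cosets of $3Z_d$, exchanged by $j\mapsto-j$, and $c$ takes inverse values on them. These values are fixed by every $\sigma_u$ with $u\equiv1\bmod 3$, so that they lie in $\Q(\omega)$. Let $h$ generate the Sylow $3$--subgroup of $Z_d$. By (\ref{eq:Differences}), $h=j-j'$ with $j$, $j'\in U_d$ in different cosets. Consequently $c(h)=c(j)^2$. There are two cases.

If $h$ does not generate the Sylow $3$--subgroup of $\Z/L$, then $\beta=0$ on $U_d$. Moreover $h\in6Z_m$ for some $m$ that occurs, so that $c(j)^2=1$.

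Otherwise we can use the same $h$ for all such $d$, and choose it with $\beta(h)=-1$. This forces $\beta(j)=1$. Hence $c^2$ is constant on the set of all $j\in J$ with $\beta(j)=1$.

Altogether, there are a number $\gamma\in\Q(\omega)$ with $\gamma\bar\gamma=1$, and signs $\epsilon_d$, such that
$$
c(j)=\epsilon_d\,\gamma^{\beta(j)}\qquad\text{for } j\in U_d\subset J.
$$

We claim that $\gamma$ is a unit of $\Z[\omega]$. If not, $\gamma$ has negative valuation at some maximal ideal $\mathfrak p$. Since $\gamma\bar\gamma=1$, we have $\mathfrak p\neq\bar{\mathfrak p}$, so that the residue characteristic $p$ is neither $2$ nor $3$. Set
$$
g=\bigl(1+\omega^{-1}s^{L/3}+\omega^{-2}s^{2L/3}\bigr)f_\alpha,
$$
and define $g'$ in the same way from $f'_\alpha$. Then $\widehat g(j)=3\widehat f_\alpha(j)$ if $\beta(j)=1$, and $\widehat g(j)=0$ otherwise. Because $J$ generates $\Z/L$, we can choose $\alpha$ so that $g\neq0$. Each coefficient of $g$ is the sum of a subset of $\{1,\omega,\omega^2\}$, and is therefore $0$ or a unit. Lemma~\ref{lem:Congruence} now applies to $g_\pm=g\pm\gamma^{-1}g'$, and provides $d=p^kd'$ with $\epsilon_d\neq\epsilon_{d'}$.

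Take $j'\in U_{d'}$, and let $h$ generate the Sylow $p$--subgroup of $Z_d$. Then $j'+h\in U_d$ and $h\in6Z_d$. It follows that $c(j'+h)=c(j')$ and $\beta(j'+h)=\beta(j')$, so that $\epsilon_d=\epsilon_{d'}$. This contradiction proves the claim.

Thus $\pm\gamma$ is a power of $\omega$, and a translation by a multiple of $L/3$ makes $\gamma=\pm1$.
\end{proof}

\subsection{The prime 2}

\begin{lem}
\label{lem:Two}
Suppose that $c$ is equal to a constant $\epsilon_d=\pm1$ on each $U_d\subset J$, and is not identically $1$. Then $L$ is even, and $c(h)=-1$ for every generator $h$ of the Sylow $2$--subgroup of $\Z/L$.
\end{lem}

\begin{proof}
By (\ref{eq:Differences}), $c=1$ on $2Z_m$ whenever $m$ occurs. Choose $\alpha$ with $f_\alpha\neq f'_\alpha$. The elements $g_\pm=f_\alpha\pm f'_\alpha$ are congruent modulo $2$, and $g_-$ has a coefficient equal to $\pm1$. Lemma~\ref{lem:Congruence} provides $d=2^kd'$, with $k\geq1$ and $\epsilon_d=-\epsilon_{d'}$.

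Let $h$ generate the Sylow $2$--subgroup of $Z_d$. For $j'\in U_{d'}$ we have $j'+h\in U_d$, so that $c(h)=-1$. If $h$ did not generate the Sylow $2$--subgroup of $\Z/L$, it would belong to $2Z_m$ for some $m$ that occurs, and $c(h)$ would be $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Deck}]
Normalize $c$ as in Lemma~\ref{lem:Three}. If $c$ is not identically $1$, Lemma~\ref{lem:Two} applies. Translating by $L/2$ then multiplies $c(j)$ by $(-1)^j$. The new function is still a constant sign on each $U_d$, and it takes the value $+1$ at the generators of the Sylow $2$--subgroup. By Lemma~\ref{lem:Two} again, it is identically $1$.
\end{proof}

\section{The case of the free group}

We first remove the condition on determinants. Define $\GL_n$--equivalence in the same way as $\SL_n$--equivalence.

\begin{lem}
\label{lem:SLGL}
If $n\geq3$, two $\SL_n$--equivalent elements $u$, $v$ of a free group $G$ are $\GL_m$--equivalent for every $m\leq n$.
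\end{lem}

\begin{proof}
For a homomorphism $\chi\colon G\to\C^*$, the representation $\diag(\chi,\chi,\chi^{-2},1,\dots,1)$ gives
$$
2\chi(u)+\chi(u)^{-2}=2\chi(v)+\chi(v)^{-2}.
$$
This is an identity between Laurent polynomials in the values of $\chi$ on a basis. It forces $u$ and $v$ to have the same image in the abelianization of $G$. Every representation of $G$ in $\GL_n(\C)$ is the product of some $\chi$ with a representation in $\SL_n(\C)$, which proves the case $m=n$. For smaller $m$, add a trivial summand.
\end{proof}

\begin{lem}
\label{lem:Positive}
Let $u$ and $v$ be words in a finite alphabet. Suppose that $\Tr X_u=\Tr X_v$ for every assignment of a matrix $X_y\in\GL_4(\C)$ to each letter $y$. Then $v$ is a cyclic permutation of $u$.
\end{lem}

\begin{proof}
The hypothesis is an identity between polynomials in the matrix entries. Scalar matrices show that each letter appears equally often in $u$ and in $v$. Let $L$ be their common length, and write $u=y_1\dots y_L$. Then
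$$
\Tr X_u=\sum_{s\colon\Z/L\to\{1,2,3,4\}}\ \prod_{i\in\Z/L}(X_{y_i})_{s_{i-1}s_i}.
$$

Fix $k\in\{2,3,4\}$. Let $X_y$ have diagonal entries $\lambda_1,\dots,\lambda_4$, and an entry $\epsilon_{a,y}$ in position $(a-1,a)$ for $a=1,\dots,k$, where the index $0$ stands for $k$. All other entries are $0$.

Choose letters $z_1,\dots,z_k$ and positive integers $\ell_1,\dots,\ell_k$ with sum $L$. A state contributes the monomial $\prod_{a=1}^k\epsilon_{a,z_a}\lambda_a^{\ell_a-1}$ exactly when it runs once through the values $1,\dots,k$, entering the value $a$ at a letter $z_a$ and keeping it for $\ell_a$ steps. The coefficient of this monomial is therefore the number of $i\in\Z/L$ such that
$$
y_{i+\ell_1+\dots+\ell_{a-1}}=z_a\qquad\text{for } a=1,\dots,k.
$$
These numbers are the same for $u$ and $v$.

Let $E_y$ and $E'_y\subset\Z/L$ be the sets of positions of the letter $y$ in $u$ and in $v$. We have checked the hypothesis of Theorem~\ref{thm:Deck} for up to four distinct shifts $k_a$. When two shifts coincide, the corresponding sets are equal or disjoint, so that the hypothesis holds in this case too. Theorem~\ref{thm:Deck} concludes the proof.
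\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Free}]
The statement about positive words follows from Lemmas~\ref{lem:SLGL} and \ref{lem:Positive}.

Now let $u$ and $v$ be $\SL_n$--equivalent elements of a free group, with $n\geq8$, and represent their conjugacy classes by cyclically reduced words. Any assignment of matrices $X_y\in\GL_4(\C)$ to the letters is a system of shear matrices. Since $\dim W=2$, the representation $\rho_X$ has dimension $8$. By Lemma~\ref{lem:SLGL} and Proposition~\ref{prop:Top}, $\Tr X_u=\Tr X_v$. By Lemma~\ref{lem:Positive}, the two words are cyclic permutations of each other.

Finally, L.~Louder and N.~Touikan \cite{LT} proved that any two non-conjugate elements of a tower over a free group have non-conjugate images under some homomorphism to a free group. Fundamental groups of closed orientable surfaces of genus at least $2$ are such towers. Homomorphisms preserve $\SL_n$--equivalence, so that the surface case follows from the free case.
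\end{proof}

\section{The case of a right-angled Artin group}

\subsection{Admissible characters}

Let $\mathcal O$ be the ring of rational functions over $\Q$, in variables $z_1,z_2,\dots$, that are regular at the origin. A representation of a finitely generated group in $\GL_n(\mathcal O)$ is \emph{admissible} if its value at the origin has finite image. This property is preserved by direct sums, tensor products, exterior powers, pull-backs, and induction from finite index subgroups.

We call a group \emph{trace separated} if the character of some admissible representation takes distinct values on distinct conjugacy classes.

\begin{lem}
\label{lem:Combine}
If finitely many admissible characters together separate the conjugacy classes of $\Gamma$, then $\Gamma$ is trace separated.
\end{lem}

\begin{proof}
Rename the variables so that these characters $\chi_1,\dots,\chi_k$ involve disjoint sets of variables. Let $B$ be an integer larger than twice all their dimensions, and set $\chi=\sum_jB^j\chi_j$.

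Suppose that $\chi(u)=\chi(v)$. Because the variables are disjoint, each $\delta_j=\chi_j(u)-\chi_j(v)$ is a constant. Evaluation at the origin shows that $\delta_j$ is an integer with $|\delta_j|<B$. The relation $\sum_j B^j\delta_j=0$ then forces every $\delta_j$ to vanish.
\end{proof}

The rest of this section proves the following.

\begin{prop}
\label{prop:RAAG}
Every finitely generated right-angled Artin group $G$ is trace separated.
\end{prop}

Adjacent letters can be exchanged, so that the position of a letter in a word no longer has an intrinsic meaning. We will instead measure distances among letters that cannot be exchanged, in the spirit of the heaps of \cite{Vie}.

\subsection{Patterns}

A \emph{wire} is a subset $e\subset\X$ that consists of one generator, or of two non-adjacent generators. A letter $y$ \emph{lies on} $e$ if $|y|\in e$. Two letters lie on a common wire if and only if they are not adjacent.

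Let $w=y_1\dots y_L$ be a word, extended periodically. Suppose that $i<j$, and that $y_i$ and $y_j$ lie on $e$. The \emph{$e$--distance} from $i$ to $j$ is the number of positions in $(i,j]$ whose letter lies on $e$.

A \emph{pattern} $\pi$ is a finite connected directed graph, without loops but possibly with multiple arcs, endowed with the following data:
\begin{enumerate}
\item a letter $y(\nu)$ for each vertex $\nu$;
\item for each arc $a$, a wire $e(a)$ on which the letters of both its ends lie;
\item for each arc $a$, an integer $\ell(a)\geq1$.
\end{enumerate}
The \emph{shape} of $\pi$ is what remains when the integers $\ell(a)$ are forgotten. Its \emph{size} is the larger of its number of vertices and its number of arcs.

An \emph{occurrence} of $\pi$ in $w$ is a map $i$ from the vertices of $\pi$ to $\Z$, not necessarily injective, with the following properties. For every vertex, $y_{i(\nu)}=y(\nu)$. For every arc $a$ from $\nu$ to $\nu'$, we have $i(\nu)<i(\nu')$, and the $e(a)$--distance from $i(\nu)$ to $i(\nu')$ is $\ell(a)$.

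Since $\pi$ is connected, an occurrence is determined by the image of any one vertex. Let $N_\pi(w)$ be the number of occurrences modulo translation by $L$.

\subsection{Counting patterns by a state sum}

Fix a shape. Introduce a variable $\epsilon_\nu$ for each vertex and a variable $\lambda_a$ for each arc. We will define matrices on $\bigotimes_a\Q^2$, with one factor for each arc.

Let $y$ be a letter, and let $U$ be a set of vertices labelled by $y$. If $y$ does not lie on $e(a)$, set $m_a(y,U)=1$. If it does, let $m_a(y,U)$ be
$$
\begin{pmatrix}1&0\\0&\lambda_a\end{pmatrix},\qquad
\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\begin{pmatrix}0&0\\ \lambda_a&0\end{pmatrix}
\qquad\text{or}\qquad 0,
$$
according to whether $U$ contains no end of $a$, only its tail, only its head, or both ends. Define
$$
X_y=\sum_U\ \Bigl(\prod_{\nu\in U}\epsilon_\nu\Bigr)\bigotimes_a m_a(y,U).
$$

The matrix $X_y$ acts only on those factors $a$ for which $y$ lies on $e(a)$. Adjacent letters therefore give commuting matrices. In addition, $X_y$ is the identity when all $\epsilon_\nu=0$ and all $\lambda_a=1$. We thus have a system of shear matrices over a field of rational functions. If we use $t-1$, the $\epsilon_\nu$ and the $\lambda_a-1$ as the variables $z_i$, the representation $\rho_X$ of (\ref{eq:Rho}) is trivial at the origin, and is consequently admissible.

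\begin{lem}
\label{lem:Count}
Let $\pi$ be a pattern of the given shape, and let $N>\sum_a\ell(a)$. The coefficient of $\prod_\nu\epsilon_\nu\prod_a\lambda_a^{\ell(a)}$ in $\Tr X_{w^N}$ is $N\cdot N_\pi(w)$.
\end{lem}

\begin{proof}
Expand the product $X_{w^N}$. The terms involving $\prod_\nu\epsilon_\nu$ correspond to the maps $i$ from the vertices to $\Z/NL$ such that $y_{i(\nu)}=y(\nu)$. The trace of such a term is a product over the arcs.

An arc $a$ from $\nu$ to $\nu'$ contributes $0$ if $i(\nu)=i(\nu')$. Otherwise it contributes $\lambda_a^\ell$, where $\ell$ counts the letters lying on $e(a)$ in the cyclic interval $(i(\nu),i(\nu')]$.

When $\ell=\ell(a)$, this interval contains at most $\ell(a)L$ positions. The signed sum of the lengths of these intervals along a simple cycle of $\pi$ is a multiple of $NL$, and its absolute value is less than $NL$. It is therefore $0$. Hence the contributing maps are exactly the reductions modulo $NL$ of the occurrences of $\pi$, and there are $N\cdot N_\pi(w)$ of them.
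\end{proof}

\subsection{Recovering the word}

\begin{lem}
\label{lem:Recover}
If two words $u$ and $v$ satisfy $N_\pi(u)=N_\pi(v)$ for every pattern $\pi$ of size at most $4r+11$, they represent conjugate elements of $G$.
\end{lem}

\begin{proof}
Patterns with one vertex show that each letter appears equally often in $u$ and in $v$. Consider the graph whose vertices are the generators that appear, with an edge for each non-adjacent pair. Each component $S$ of this graph determines subwords $u_S$ and $v_S$, and letters from different components commute. It suffices to conjugate each $u_S$ to $v_S$ by a word in $S$. Patterns whose wires are contained in $S$ have the same counts in $u$ and in $u_S$, and similarly for $v$. We may therefore assume that there is only one component $S$. Let $L$ be the common length of $u$ and $v$.

\smallskip
We first align the two words. Fix $x_0\in S$. In the periodic extension of each word, number consecutively by $\Z$ the positions that carry $x_0^{\pm1}$, and let $n$ be the number of such positions in one period.

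A \emph{rooted pattern} is a pattern of size at most $r+2$, with a distinguished vertex labelled by $x_0^{\pm1}$. For a rooted pattern $\pi$, let $E_\pi\subset\Z/n$ consist of those $j$ such that $\pi$ occurs in $u$ with its root at the position numbered $j$. Define $E'_\pi$ similarly for $v$.

Consider four rooted patterns $\pi_a$ and four elements of $\Z/n$, represented by integers $k_1<k_2<k_3<k_4$. Join the root of $\pi_a$ to the root of $\pi_{a+1}$ by an arc with wire $\{x_0\}$ and length $k_{a+1}-k_a$. The resulting pattern $\pi$ has size at most $4r+11$, and
$$
N_\pi(u)=\Bigl|\,\bigcap_{a=1}^4(E_{\pi_a}-k_a)\Bigr|.
$$
The same formula holds for $v$. By Theorem~\ref{thm:Deck}, there are a position $b(x_0)$ in $u$ and a position $b'(x_0)$ in $v$, both carrying $x_0^{\pm1}$, at which exactly the same rooted patterns occur.

\smallskip
We next match the other positions. Choose a spanning tree of $S$, rooted at $x_0$. For each $x\neq x_0$, choose a position $b(x)$ in $u$ that carries $x^{\pm1}$ and comes after the position chosen for the parent of $x$. These positions form an occurrence of a rooted pattern $\tau$, whose arcs and wires are the edges of the tree. Let the $b'(x)$ be the positions of the occurrence of $\tau$ in $v$ with root at $b'(x_0)$.

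In $u$, number the positions carrying $x^{\pm1}$ consecutively as $(x,j)$, with $j\in\Z$ and $(x,0)=b(x)$. Do the same in $v$, using $b'(x)$. Matching positions with the same name defines a bijection $\theta\colon\Z\to\Z$ such that $\theta(i+L)=\theta(i)+L$.

We claim that $\theta$ preserves letters, and preserves the order of any two positions whose letters are not adjacent. Let $(x,j)<(x',j')$ be two such positions in $u$. If $j\neq0$, add to $\tau$ a vertex for $(x,j)$, joined to $b(x)$ by a suitably directed arc with wire $\{x\}$ and length $|j|$. Do the same for $(x',j')$. Then add an arc from $(x,j)$ to $(x',j')$ with wire $\{x,x'\}$. Give the new vertices and the last arc the letters and the length that they have in $u$.

This rooted pattern occurs in $u$ at $b(x_0)$, and hence in $v$ at $b'(x_0)$. In the second occurrence, the ends of the last arc are necessarily the positions named $(x,j)$ and $(x',j')$. This proves the claim.

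\smallskip
It remains to produce a conjugating element. For a finite set $I\subset\Z$, let $v(I)\in G$ be the product of the letters of $v$ at the positions of $I$, in increasing order. The claim shows that $u=v(\theta[1,L])$ in $G$.

Set $D=\theta(-\infty,0]$. Since $\theta(i)-i$ is bounded, $D$ is bounded above and contains $(-\infty,M]$ for some multiple $M$ of $L$. Let $D_0=D\cap(M,\infty)$ and $g=v(D_0)$. The set $I=(D+L)\cap(M,\infty)$ has two decompositions
$$
I=(M,M+L]\sqcup(D_0+L)=D_0\sqcup\theta[1,L].
$$
The first one gives $v(I)=vg$. In the second one, by the claim, a position of $D_0$ precedes every position of $\theta[1,L]$ whose letter is not adjacent to its own. Therefore $v(I)=gu$, and $vg=gu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RAAG}]
There are finitely many shapes of size at most $4r+11$. Consider the corresponding representations $\rho_X$, together with all their exterior powers. Suppose that the characters of all these admissible representations agree on two cyclically reduced words $u$ and $v$.

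Then $\rho_X(u)$ and $\rho_X(v)$ have the same characteristic polynomial, so that $\Tr\rho_X(u^N)=\Tr\rho_X(v^N)$ for every $N$. Specializing to $\epsilon_\nu=0$ and $\lambda_a=1$ gives the same equality for the identity system. By Proposition~\ref{prop:Top}, $\Tr X_{u^N}=\Tr X_{v^N}$. Lemmas~\ref{lem:Count} and \ref{lem:Recover} now show that $u$ and $v$ are conjugate. Lemma~\ref{lem:Combine} completes the proof.
\end{proof}

\section{Subgroups of finite index}

\subsection{Passing to a larger group}

\begin{lem}
\label{lem:Up}
If $\Gamma$ has unique roots and contains a trace separated subgroup $K$ of finite index, then $\Gamma$ is trace separated.
\end{lem}

\begin{proof}
Let $\chi$ be an admissible character separating the conjugacy classes of $K$, and let $N$ be the index of $K$. Induce the representations with characters $\chi,\chi^2,\dots,\chi^N$ to $\Gamma$. Suppose that the characters of all exterior powers of the induced representations agree on $u$ and $v$.

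The induced characters then agree on $u'=u^{N!}$ and $v'=v^{N!}$. These two elements lie in every conjugate of $K$, so that
$$
\sum_{g\in\Gamma/K}\chi(g^{-1}u'g)^j=\sum_{g\in\Gamma/K}\chi(g^{-1}v'g)^j
\qquad\text{for } j=1,\dots,N.
$$
By Newton's identities, $\chi(u')=\chi(g^{-1}v'g)$ for some $g$. Hence $u'$ and $v'$ are conjugate in $\Gamma$. Since roots are unique, so are $u$ and $v$. We conclude by Lemma~\ref{lem:Combine}.
\end{proof}

\subsection{Passing to a smaller group}

We will use the solution of the conjugacy problem in right-angled Artin groups \cite{Ser, CGW}: two cyclically reduced words represent conjugate elements if and only if they are related by cyclic permutations and by exchanges of consecutive adjacent letters.

In the next proof, the homomorphism $\phi$ is a variant of the hyperplane labelling of \cite{HW}, and the use of commuting retractions is borrowed from A.~Minasyan \cite{Min}.

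\begin{lem}
\label{lem:Down}
Let $H$ be a finite index subgroup of a finitely generated right-angled Artin group $G$. There are a finite index subgroup $K\subset H$, a finitely generated right-angled Artin group $\widehat G$, and a homomorphism $\phi\colon K\to\widehat G$ that is injective on conjugacy classes.
\end{lem}

\begin{proof}
For $Y\subset\X$, let $R_Y\colon G\to G$ be the retraction that kills the generators outside $Y$. We have $R_YR_{Y'}=R_{Y\cap Y'}$. Choose a finite index normal subgroup $K_0$ of $G$ contained in $H$, and set $K=\bigcap_YR_Y^{-1}(K_0)$. This is a finite index normal subgroup, contained in $K_0$ and preserved by every $R_Y$. The $R_Y$ therefore act on the finite group $Q=G/K$.

For $x\in\X$, let $\lk(x)$ be the set of generators adjacent to $x$, and let $Q_x\subset Q$ be the subgroup generated by the image of $\lk(x)$. This is the fixed set of $R_{\lk(x)}$. Composing these retractions shows that, for non-empty $S\subset\X$,
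\begin{equation}
\label{eq:Helly}
\bigcap_{x\in S}Q_x\ \text{ is generated by the image of }\ \bigcap_{x\in S}\lk(x).
\end{equation}

Let $\widehat G$ have one generator $(x,qQ_x)$ for each $x\in\X$ and each coset of $Q_x$ in $Q$. Declare two of these generators adjacent when their first coordinates are adjacent.

For $a\in G$ and a word $w=y_1\dots y_L$, let $q_i\in Q$ be the image of $ay_1\dots y_i$. Define a word $\phi_a(w)$ in $\widehat G$ by replacing $y_i$ with $(x,q_{i-1}Q_x)$ if $y_i=x$, and with $(x,q_iQ_x)^{-1}$ if $y_i=x^{-1}$. A cancellation in $w$ induces a cancellation in $\phi_a(w)$. An exchange of consecutive adjacent letters induces the corresponding exchange, since each of the two letters belongs to the subgroup $Q_x$ of the other. In addition, $\phi_a(ww')=\phi_a(w)\phi_{aw}(w')$. It follows that $\phi_1$ defines a homomorphism $\phi\colon K\to\widehat G$.

Suppose that $\phi(u)$ and $\phi(v)$ are conjugate. Write $u=au_0a^{-1}$ and $v=bv_0b^{-1}$, with $u_0$ and $v_0$ cyclically reduced. The words $\phi_a(u_0)$ and $\phi_b(v_0)$ are cyclically reduced, and represent conjugates of $\phi(u)$ and $\phi(v)$. They are therefore related by exchanges and cyclic permutations.

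Perform the same moves on $u_0$. Replace $a$ by $ay$ whenever a first letter $y$ is moved to the end, and do the opposite for the inverse move. We arrive at a situation where
$$
u=av_0a^{-1}\qquad\text{and}\qquad\phi_a(v_0)=\phi_b(v_0)\ \text{ letter by letter.}
$$
If $v_0$ is empty, then $u=v=1$. Otherwise write $v_0=y_1\dots y_L$ and $g=b^{-1}a$, and let $g_i\in Q$ be the image of $(y_1\dots y_i)^{-1}g\,(y_1\dots y_i)$.

With $x=|y_i|$, the equality of the $i$--th letters says that $g_{i-1}$ or $g_i$ belongs to $Q_x$. Since $x$ centralizes $Q_x$, we get $g_{i-1}=g_i\in Q_x$. Thus $g_0$ belongs to $Q_x$ for every generator $x$ appearing in $v_0$. By (\ref{eq:Helly}), $g=kc$ where $k\in K$ and where $c$ commutes with $v_0$. Finally,
$$
u=bgv_0g^{-1}b^{-1}=(bkb^{-1})\,v\,(bkb^{-1})^{-1},
$$
and $bkb^{-1}\in K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Special}]
By hypothesis, a finite index subgroup $\Gamma_0$ of $\Gamma$ is a retract of a finite index subgroup $H$ of a right-angled Artin group $G$. By Lemma~\ref{lem:Down} and Proposition~\ref{prop:RAAG}, $H$ has a trace separated subgroup of finite index. The group $G$ is residually torsion-free nilpotent \cite{DK}, and consequently has unique roots. Lemma~\ref{lem:Up} then shows that $H$ is trace separated.

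Two elements of the retract $\Gamma_0$ that are conjugate in $H$ are conjugate in $\Gamma_0$. Thus $\Gamma_0$ is trace separated, and so is $\Gamma$ by Lemma~\ref{lem:Up}. To obtain a real representation, replace the variables by algebraically independent real numbers.
\end{proof}

\section{Finite quotients}

The last step is a reduction modulo a small prime, of the kind used in \cite{Bou, LLM}.

\begin{proof}[Proof of Theorem~\ref{thm:Growth}]
We have constructed a representation $\rho$ of $\Gamma$ in $\GL_n(\Q(z_1,\dots,z_k))$ whose character separates conjugacy classes. When $\Gamma$ is free, Theorem~\ref{thm:Free} allows us to take $n=8$, by sending a basis to matrices whose entries are independent variables.

Let $D\in\Z[z_1,\dots,z_k]$ be a common denominator for the images of the generators and of their inverses. If $u$ and $v$ are non-conjugate and have length at most $\ell$, with $\ell\geq1$, then
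$$
\Delta=D^{\ell+1}\bigl(\Tr\rho(u)-\Tr\rho(v)\bigr)
$$
is a non-zero multiple of $D$ in $\Z[z_1,\dots,z_k]$. For a constant $C_1$ depending only on $\rho$ and $D$, its degree is at most $C_1\ell$ and its coefficients are bounded by $\mathrm e^{C_1\ell}$.

By Chebyshev's estimates, there is a constant $C$ such that the product of the primes in $(C_1\ell,C\ell]$ exceeds $\mathrm e^{C_1\ell}$ for every $\ell\geq1$. For one of these primes $p$, the reduction of $\Delta$ modulo $p$ is non-zero. Since $p>\deg\Delta$, there is a point of $\F_p^k$ where $\Delta$ does not vanish, and $D$ does not vanish there either. Evaluating $\rho$ at this point gives a homomorphism $\Gamma\to\GL_n(\F_p)$ under which $u$ and $v$ have different traces.
\end{proof}

\end{document}
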